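\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Lint}{L_{\mathrm{int}}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{The Hawking effect in the Sine--Gordon model at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the massless Sine--Gordon field with $\beta^2<4\pi$ on a two-dimensional black hole. If there is a cosmological horizon, we use no cutoff of any kind; in the asymptotically flat case the coupling is switched off at large radius. We show that for every strength of the coupling, each normal state converges in norm at late times to one and the same stationary state. We then prove that in this state the black hole horizon emits thermal radiation at the Hawking temperature. Finally, we show that the energy flux converges, and express its limit through the quantum-corrected trace of the stress tensor.
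\end{abstract}

\section{Introduction}

The massless Sine--Gordon model is one of the few interacting field theories that can be constructed directly in real time. On a two-dimensional spacetime its action is
\begin{equation}
\int\Big[-\tfrac12\nabla^\mu\phi\nabla_\mu\phi+g\,(V_\beta+V_{-\beta})\Big]\dd\mathrm{vol},
\qquad V_{\pm\beta}=\ee^{\pm\ii\beta\phi}.
\end{equation}
This makes it a natural test of the Hawking effect~\cite{hawking,unruh}: a quantum field around a black hole should forget its initial state and settle into a stationary one, in which the horizon radiates at the temperature $\kappa/(2\pi)$ given by its surface gravity.

For free fields this is well understood. Fredenhagen and Haag~\cite{fh} derived the radiation from the short-distance behaviour of the state at the horizon. Convergence of the state in a collapse was proved by Bachelot~\cite{bachelot} and H\"afner~\cite{haefner}, and with a rate by Drouot~\cite{drouot}. The limiting Unruh state was constructed by Dappiaggi, Moretti and Pinamonti~\cite{dmp}, and by Hollands, Wald and Zahn~\cite{hwz} in the presence of a cosmological horizon.

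For interacting fields much less is known. The arguments of Gibbons and Perry~\cite{gp} and Sewell~\cite{sewell} concern equilibrium states, and do not say which state is reached. Leahy and Unruh~\cite{lu} and Collini, Moretti and Pinamonti~\cite{cmp} computed low-order corrections. In de Sitter space, an interacting equilibrium state was constructed in~\cite{fhn}, and relaxation was shown order by order in~\cite{hollands,mm}. The closest earlier work is that of Bouvier and G\'erard~\cite{bg}, who proved the Hawking effect for a toy model of fermions. Their interaction is a bounded polynomial in smeared fields, so it has a built-in ultraviolet cutoff and is not local. To our knowledge, the problem has remained open for every local interacting theory, even at weak coupling.

The Sine--Gordon model itself has mostly been studied in Euclidean signature; see~\cite{froehlich} and, for recent progress, \cite{meyer,brv,gupa}. In Minkowski space and for $\beta^2<4\pi$, Bahns and Rejzner~\cite{br} summed the series for the S-matrix, and the local net was obtained in~\cite{bfr}. Thermal states of the massive model were constructed in~\cite{bpr}, and the de Sitter model in~\cite{cfm}. Fr\"ob and Cadamuro~\cite{fc} treated the stress tensor and found that its potential term acquires the factor $1-\beta^2/(8\pi)$. Their convergence proof, which refines~\cite{br}, splits the correlation functions of vertex operators into two light-cone factors and writes each as a power of a Cauchy determinant. These bounds grow with the volume of the interaction region, and so do not reach late times.

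In this paper, we use that splitting for operators instead of expectation values. Raising a light-cone factor from its fractional power to the first power gives a free fermion, whose anticommutation relation yields bounds valid in every state. These bounds control the interaction for an infinite time, and let us prove the Hawking effect with no smallness condition on $g$.

We take the metric $-f(r)\dd t^2+\dd r^2/f(r)$ with $f>0$ on $(r_1,r_2)$, $f(r_1)=0$ and $f'(r_1)=2\kappa>0$. The functions $f$ and $g=g(r)$ are real and smooth near the closure of this interval. There are two cases.
\begin{itemize}
\item[(A)] $r_2<\infty$, $f(r_2)=0$ and $f'(r_2)=-2\kappa'<0$. Here $g$ is arbitrary, for instance any constant. This includes the Schwarzschild--de Sitter and de Sitter metrics.
\item[(B)] $r_2=\infty$, $f\to1$, and $g$ vanishes for large $r$. We put $\kappa'=0$. This includes the Schwarzschild metric.
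\end{itemize}
With $\dd x=\dd r/f$, $u=t-x$ and $v=t+x$, let
\begin{equation}
U(u)=\frac{1-\ee^{-\kappa u}}{\kappa},\qquad V(v)=\frac{1-\ee^{-\kappa' v}}{\kappa'},
\end{equation}
where $V(v)=v$ in case (B). The metric becomes $-\Lambda\dd U\dd V$ with $\Lambda=f\ee^{\kappa u+\kappa'v}$, and extends smoothly across the future horizons $U=1/\kappa$ and $V=1/\kappa'$. The time translation $\gamma_t$ acts by an affine map on each of $U$ and $V$.

Let $I=[0,U_+]$ with $U_+$ slightly larger than $1/\kappa$. Let $J=[0,V_+]$ with $V_+$ slightly larger than $1/\kappa'$, or $J=[0,\infty)$ in case (B). Write $I_t=\gamma_tI$ and $J_t=\gamma_tJ$. We give initial data on the null surface
\[
\Sigma=(I\times\{0\})\cup(\{0\}\times J),
\]
which crosses the horizons, and take $M=\bigcup_{t\in\mathbb R}\gamma_t\Sigma$ as spacetime. Let $\omega_0$ be the vacuum of the free field in the coordinates $(U,V)$, which is the free Unruh state. Let $\cM$ be the von Neumann algebra of the data on $\Sigma$ in this representation (section~\ref{sec:pre}).

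Our first result is preparatory.

\begin{theorem}[Dynamics]\label{thm:dyn}
Let $0<\beta^2<4\pi$. For each bounded finite union $R\subset M$ of light-cone rectangles, the time-ordered exponential $S(R)$ of the interaction exists as a norm limit. It is unitary and factorises causally. The interacting observables to the future of $\Sigma$ belong to $\cM$, and time translations act on them by a semigroup $(\alpha_t)_{t\ge0}$ of normal unital $*$-endomorphisms of $\cM$.
\end{theorem}

The main result is the following.

\begin{theorem}[Relaxation]\label{thm:relax}
Let $0<\beta^2<4\pi$, in case (A) or (B), with no restriction on the size or sign of $g$. There is exactly one normal state $\omega_\infty$ on $\cM$ that is invariant under all $\alpha_t$. Every normal state $\omega$ satisfies
\begin{equation}
\lim_{t\to\infty}\norm{\omega\circ\alpha_t-\omega_\infty}=0 .
\end{equation}
\end{theorem}

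\begin{remark}
The history before $\Sigma$, such as a collapse, enters only through $\omega$. Normality is our regularity condition at the horizons. It is unaffected by an earlier interaction in a compact region, and by smooth changes of the null coordinates on bounded intervals, since both are implemented by unitaries.
\end{remark}

\begin{remark}
The idea of the proof is that an outgoing wave of steep slope makes the cosine oscillate rapidly, which switches the interaction off and lets all earlier excitations escape. By the Reeh--Schlieder theorem, such a wave can be produced by an operator behind the horizon. It is therefore present in the radiation with a small but fixed probability, and Doeblin's argument applies. Controllability is used in a similar way for classical heat conduction in~\cite{epr}.
\end{remark}

Next we identify the radiation. Let $\cA_s\subset\cM$ be generated by the outgoing current $\partial_U\phi$ on $I_s\times\{0\}$ and the ingoing current $\partial_V\phi$ on $\{0\}\times J_s$. These segments lie in the two ends $|x|\ge s/2$ of $\Sigma$, continued across the horizons. Outside the horizons, $\omega_0$ restricts to the product of a thermal state at temperature $\kappa/(2\pi)$ for the outgoing current and one at $\kappa'/(2\pi)$ for the ingoing current~\cite{unruh,sewell}. Temperature zero means the vacuum.

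\begin{theorem}[Hawking temperature]\label{thm:temp}
Under the assumptions of Theorem~\ref{thm:relax}, and with $\nu=1-\beta^2/(8\pi)$, we have for large $s$
\begin{equation}
\big\lVert(\omega_\infty-\omega_0)|_{\cA_s}\big\rVert\le C\big(\ee^{-\nu\kappa s}+\ee^{-\nu\kappa's}\big),
\end{equation}
where the second term is omitted in case (B).
\end{theorem}

Finally, we consider the components $T_{uu}$ and $T_{vv}$ of the interacting stress tensor, smeared along null segments in the static region.

\begin{theorem}[Energy flux]\label{thm:flux}
Make the assumptions of Theorem~\ref{thm:relax}. Let $\omega$ be a normal state in which the second moments of the smeared free stress tensor stay bounded under free translations to the future, as they do for $\omega_0$. Then the expectation values of $T_{uu}$ and $T_{vv}$ converge at late times to those in $\omega_\infty$. The flux $\Phi=\omega_\infty(T_{uu}-T_{vv})$ does not depend on the position, and
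\begin{equation}\label{eq:flux}
\Phi=\frac{\kappa^2-\kappa'^2}{48\pi}
+\frac12\int_{r_1}^{r_2}\Big[\Big(1-\frac{\beta^2}{8\pi}\Big)f'g+fg'\Big]\,\omega_\infty(V_\beta+V_{-\beta})\dd r .
\end{equation}
If $g=\lambda g_0$ with $|\lambda|\le1$, the last term is bounded by $C|\lambda|$.
\end{theorem}

\begin{remark}
For constant $g$, equation~\eqref{eq:flux} is the relation of Christensen and Fulling~\cite{cf} between flux and trace, with the corrected trace of~\cite{fc} added to the conformal anomaly.
\end{remark}

We use the following conventions. We set $\hbar=c=k_{\mathrm B}=1$, as well as the normal-ordering scale, and write
\[
a=\frac{\beta^2}{4\pi}\in(0,1),\qquad \nu=1-\frac a2\in\big(\tfrac12,1\big).
\]
Rectangles are products of closed intervals in $U$ and $V$, and $|c|$ is the coordinate area of $c$. Constants $C$ may depend on $\beta$, $f$ and $g$, but never on the time.

Several questions remain open. We obtain no rate in Theorem~\ref{thm:relax}. For $\kappa\ne\kappa'$ we show that $\Phi\neq0$ only at weak coupling. The proof also does not cover $\beta^2\ge4\pi$, or a constant coupling in case (B).

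\section{The interacting theory}

\subsection{Preliminaries}\label{sec:pre}

The free field is a sum of two chiral fields, one depending on $U$ and one on $V$. We describe either of them, with coordinate $y$. For real $\rho\in C_c^\infty(\mathbb R)$ with charge $\int\rho\in\mathbb Z$, the Weyl operator $W(\rho)$ stands for $\exp(\ii\beta\int\rho\phi)$. The relations and the vacuum are
\begin{align}
W(\rho)W(\rho')&=\exp\Big[\frac{\ii\pi a}{2}\iint\rho(y)\rho'(y')\operatorname{sgn}(y-y')\Big]\,W(\rho+\rho'),\label{eq:weyl}\\
\omega_0(W(\rho))&=\delta_{0,\int\rho}\,\exp\Big[\frac a2\iint\rho(y)\rho(y')\ln|y-y'|\Big].\label{eq:vac}
\end{align}
This is one chiral half of the vacuum sector used in~\cite{fc}. The GNS space is $\cK=\bigoplus_{Q\in\mathbb Z}\cK_Q$, where $\cK_0$ is the Fock space of the current. Let $\Omega$ be the vacuum vector and $\cD$ the span of the vectors $W(\rho)\Omega$. Increasing affine maps of $y$ preserve~\eqref{eq:weyl} and~\eqref{eq:vac}, and so are unitarily implemented.

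For an interval $I'$, let $\cF(I')$ be the von Neumann algebra generated by the $W(\rho)$ supported in $I'$. Let $\cA(I')$ be the one generated by those of charge zero. The full field acts on $\cK\otimes\cK$, and we also write $\Omega$ and $\omega_0$ for the product vacuum. We define $\cM(I'\times J')$ as the algebra generated by $W(\rho)\otimes W(\rho')$, with supports in $I'$ and $J'$ and with $\int\rho=\int\rho'$. We put
\[
\cM=\cM(I\times J),\qquad \cA(I',J')=\cA(I')\,\bar\otimes\,\cA(J'),\qquad \cA_s=\cA(I_s,J_s).
\]
Averaging over the gauge group $\ee^{\ii\theta Q}$ shows that $\cA(I')$ is the gauge-invariant part of $\cF(I')$. In the same way, $\cM(I'\times J')$ is the part of $\cF(I')\bar\otimes\cF(J')$ invariant under $\ee^{\ii\theta Q}\otimes\ee^{-\ii\theta Q}$. Operators written without a tensor factor act on the outgoing field.

We need four standard facts. The first three follow directly from~\eqref{eq:weyl}.
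\begin{itemize}
\item[(i)] $\cA(I')$ commutes with $W(\rho)$ if $\rho$ vanishes on $I'$.
\item[(ii)] The algebras of rectangles with spacelike interiors commute, because the two chiral phases cancel.
\item[(iii)] For real $\varphi\in C_c^\infty(\mathbb R)$, the unitary $Y(\varphi)=W(\varphi'/(2\pi a))$ satisfies $Y(\varphi)^*W(\rho)Y(\varphi)=\ee^{\ii\int\rho\varphi}W(\rho)$.
\item[(iv)] $\cA(I')\Omega$ is dense in $\cK_0$ if $I'$ has non-empty interior (the Reeh--Schlieder theorem~\cite{rs}).
\end{itemize}

Let $j_\epsilon$ be a non-negative mollifier of width $\epsilon$, and $c_\epsilon=\exp[-\frac a2\iint j_\epsilon(y)j_\epsilon(y')\ln|y-y'|]$. For bounded $h$ of compact support, the chiral vertex operators are
\begin{equation}\label{eq:psi}
\psi_\pm(h)\,\xi=\lim_{\epsilon\to0}c_\epsilon\int h(y)\,W\big(\pm j_\epsilon(\cdot-y)\big)\xi\dd y,\qquad\xi\in\cD .
\end{equation}
The limit exists in norm. Indeed, the kernels of the scalar products of two approximants converge off the diagonal, and are dominated by $C|y-y'|^{-a}$. From~\eqref{eq:weyl} and~\eqref{eq:vac} we find
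\begin{equation}\label{eq:kernels}
\begin{split}
\langle\psi_+(y)\xi,\psi_+(y')\xi\rangle&=\big(0+\ii(y-y')\big)^{-a}N(y,y'),\\
\langle\psi_-(y')\xi,\psi_-(y)\xi\rangle&=\big(0-\ii(y-y')\big)^{-a}N(y,y'),
\end{split}
\end{equation}
with the same smooth function $N$ in both lines, and $N(y,y)=\norm\xi^2$. For $\xi=\Omega$ we have $N=1$, so that
\begin{equation}\label{eq:vacnorm}
\norm{\psi_\pm(h)\Omega}^2=\frac1{\Gamma(a)}\int_0^\infty p^{a-1}\Big|\int h(y)\ee^{\ii py}\dd y\Big|^2\dd p .
\end{equation}

Boundedness of smeared vertex operators of low dimension is known~\cite{crw,bmt,rehren}. We need it in the following form.

\begin{lemma}\label{lem:bound}
If $h$ is supported in an interval $I'$ of length $\ell$, then $\psi_\pm(h)$ extends to an element of $\cF(I')$, and
\begin{equation}
\norm{\psi_\pm(h)}\le C\ell^{(1-a)/2}\norm h_2 .
\end{equation}
In particular, $\norm{\psi_\pm(1_{I'})}\le C\ell^\nu$.
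\end{lemma}

\begin{proof}
Let first $h$ be smooth, with support in the interior of $I'=[0,\ell]$, and let $e_p(y)=\ee^{\ii py}$. We complete the powers in~\eqref{eq:kernels} to Cauchy kernels. To do so, multiply the two lines by
\[
\big(\epsilon\pm\ii(y-y')\big)^{a-1}=\frac1{\Gamma(1-a)}\int_0^\infty p^{-a}\ee^{-p\epsilon\mp\ii p(y-y')}\dd p,
\]
respectively. Add them and integrate against $\overline{h(y)}h(y')$. As $\epsilon\to0$, the sum of the kernels tends as a distribution to $N$ times
\[
\big(0+\ii(y-y')\big)^{-1}+\big(0-\ii(y-y')\big)^{-1}=2\pi\delta(y-y').
\]
Monotone convergence gives
\begin{equation}\label{eq:car}
\int_0^\infty p^{-a}\Big[\norm{\psi_+(he_p)\xi}^2+\norm{\psi_-(\bar he_p)\xi}^2\Big]\dd p=2\pi\Gamma(1-a)\norm h_2^2\norm\xi^2 .
\end{equation}
Now put $\tilde h=(\ell-\ii y)h$, so that $h=\int_0^\infty\ee^{-p\ell}\,\tilde he_p\dd p$. The Cauchy--Schwarz inequality and~\eqref{eq:car} for $\tilde h$ yield
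\[
\norm{\psi_+(h)\xi}^2\le C\norm{\tilde h}_2^2\norm\xi^2\int_0^\infty p^a\ee^{-2p\ell}\dd p\le C\ell^{1-a}\norm h_2^2\norm\xi^2 .
\]
The bound for $\psi_-(\bar h)=\psi_+(h)^*$ follows.

For small $\epsilon$, the approximants in~\eqref{eq:psi} lie in $\cF(I')$. They and their adjoints converge on $\cD$, so the limit commutes with the commutant of $\cF(I')$ and lies in $\cF(I')$. General $h$ are obtained by approximation in $L^2$.
\end{proof}

\subsection{Proof of theorem~\ref{thm:dyn} (Dynamics)}

Normal ordering with the Hadamard parametrix of the metric gives $V_{\pm\beta}=\Lambda^{-a/2}\psi_\pm(U)\otimes\psi_\pm(V)$, and the volume element is $\frac12\Lambda\dd U\dd V$. For a rectangle $c$ and a smooth function $F$, we therefore set
\begin{equation}
L(c;F)=\int_cF\,\big(\psi_+\otimes\psi_++\psi_-\otimes\psi_-\big)\dd U\dd V,\qquad G=\tfrac12g\Lambda^\nu,
\end{equation}
at first as a form on $\cD\otimes\cD$. The interaction in $c$ is $L(c;G)$.

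Apply the fundamental theorem of calculus to $F$ in each variable, starting from the lower corner of $c$. This writes $F1_c$ as a superposition of indicator functions of subrectangles, with total weight at most $C\norm F_{C^2}$. By Lemma~\ref{lem:bound}, $L(c;F)$ is thus a norm limit of finite sums of operators $\psi_\pm(h)\otimes\psi_\pm(k)$ with $h\otimes k$ supported in $c$. It lies in $\cM(c)$, and for all $c$ inside a fixed rectangle,
\begin{equation}\label{eq:Lbound}
\norm{L(c;F)}\le C\norm F_{C^2}|c|^\nu .
\end{equation}
The same bound holds if $F$ is cut off to a fixed finite union of rectangles.

A grid $\cP$ cuts a rectangle into cells by finitely many lines of constant $U$ and of constant $V$. For an additive function $L(c)\in\cM(c)$, let $S_\cP=\prod_c\ee^{\ii L(c)}$, where each cell stands to the left of all cells in its past. Two such orderings differ by exchanges of neighbouring spacelike factors, so by (ii) they give the same product. The next lemma is a two-parameter version of the sewing lemma~\cite{flm}.

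\begin{lemma}\label{lem:sew}
Suppose $\norm{L(c)}\le\eta(c):=\epsilon|c|^\nu$ for all subrectangles of $c_0$. Then $S_\cP(c_0)$ converges in norm as the grid is refined. The convergence is uniform, and the limits $S(c_0)$ are bounded, for $\epsilon$ in a bounded set. There is $K=K(\nu)$ such that $\norm{S(c)-1}\le2\eta(c)$ whenever $K\eta(c)\le1$.
\end{lemma}

\begin{proof}
We claim that for every grid,
\begin{equation}\label{eq:sew}
\norm{S_\cP(c)-1-\ii L(c)}\le K\eta(c)^2\qquad\text{if }K\eta(c)\le1 .
\end{equation}
For a single cell this holds with $K_0=1$. Suppose that $c$ is cut into parallel strips, each of which satisfies the bound with the constant $K_j$. We show by induction on the number of strips that $c$ satisfies it with
\[
K_{j+1}=\frac{K_j+20}{1-2^{1-2\nu}} .
\]
Split $c$ into a strip that contains its midline and the two remaining parts, each of area at most $|c|/2$. Each of the three factors differs from $1$ by at most $2\eta$, where $\eta=\eta(c)$. The terms of second and third order in their product are thus bounded by $20\eta^2$. The three remainders add up to at most $(K_j+2\cdot2^{-2\nu}K_{j+1})\eta^2$, which closes the induction. Applying this first to a column of cells and then to a row of columns gives~\eqref{eq:sew} with $K=K_2$.

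Let now $K\eta(c_0)\le1$, and let $\cP'$ refine $\cP$. Pass from $S_\cP$ to $S_{\cP'}$ one cell at a time, column by column. At each step, the factor on either side of the cell is a product of at most two grid products over rectangles, and is bounded by~\eqref{eq:sew}. Hence
\[
\norm{S_{\cP'}-S_\cP}\le C\sum_{c\in\cP}\eta(c)^2\le C\epsilon^2|c_0|\max_{c\in\cP}|c|^{2\nu-1},
\]
which tends to zero because $2\nu>1$. A general $c_0$ is first cut into small rectangles, whose number depends only on $\epsilon$ and $c_0$.
\end{proof}

We define $S(R;F)$ as the limit for the coupling $F1_R$, and $S(R)=S(R;G)$. In case (B) we also use unbounded regions that meet the support of $G$ in a bounded set. The following properties pass from the grid products to the limit. The operator $S(R;F)$ is analytic in $F$, is unitary for real $F$, and lies in the algebra of any rectangle containing $R$. If $R_1$ and $R_2$ have disjoint interiors, and no interior point of $R_1$ lies in the past of an interior point of $R_2$, then
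\begin{equation}\label{eq:causal}
S(R_1\cup R_2)=S(R_1)S(R_2).
\end{equation}

\begin{remark}
This is the S-matrix of perturbation theory. At order $n$, a matrix element of $S_\cP$ on $\cD\otimes\cD$ integrates a product of $n$ vertex operators. The product is time-ordered unless two points share a cell, and its modulus is independent of the order and integrable~\cite{br,fc}. By dominated convergence, the Taylor coefficients of $S$ are the time-ordered products. We do not use this below.
\end{remark}

Let $\delta_t$ be the free time translation, implemented by the affine maps $\gamma_t$. It preserves $\omega_0$. Since $c_\epsilon$ is proportional to $\epsilon^{-a/2}$ and $G\circ\gamma_t=\ee^{\nu(\kappa+\kappa')t}G$, we have $\delta_tL(c;G)=L(\gamma_tc;G)$. Therefore $\delta_tS(R)=S(\gamma_tR)$.

For a rectangle $O=I'\times J'\subset I\times J$, let
\[
P_O=\big([0,\sup I']\times[0,\sup J']\big)\setminus O
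\]
be the region between $\Sigma$ and $O$. If $P_O\subset M$, the interacting observables of $O$ are
\begin{equation}
\iota_O(A)=S(P_O)^*A\,S(P_O)\in\cM,\qquad A\in\cM(O).
\end{equation}
We define $\alpha_t=\iota_{I_t\times J_t}\circ\delta_t$, a normal unital $*$-endomorphism of $\cM$. We claim that
\begin{equation}\label{eq:cov}
\alpha_t\circ\iota_O=\iota_{\gamma_tO}\circ\delta_t .
\end{equation}
Let $P=P_{I_t\times J_t}$, and let $E$ be the part of $P$ on which $U>\sup\gamma_tI'$ or $V>\sup\gamma_tJ'$. By~\eqref{eq:causal},
\[
S(P)=S(E)S(P\setminus E),\qquad S(\gamma_tP_O)\,S(P\setminus E)=S(P_{\gamma_tO}).
\]
The set $E$ is spacelike to the rectangle $\gamma_t(O\cup P_O)$, in whose algebra $\delta_t\iota_O(A)$ lies. So $S(E)$ drops out, and~\eqref{eq:cov} follows. Taking $O=I_s\times J_s$ gives $\alpha_t\alpha_s=\alpha_{t+s}$. \qed

\section{Late-time behaviour}

\subsection{Preliminaries}

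It is convenient to keep the final surface fixed and move the initial one into the past. Thus
\begin{equation}\label{eq:alpha}
\alpha_t(A)=\delta_t\big(S(R_t)^*A\,S(R_t)\big),\qquad
R_t=\big([U(-t),U_+]\times[V(-t),\sup J]\big)\setminus(I\times J).
\end{equation}
We extend normal states of $\cM$ to normal states on all bounded operators. The first lemma says that the modes which emerge at late times are in the vacuum. The second says that they hardly interact before they emerge.

\begin{lemma}\label{lem:fresh}
Let $I''$ be a bounded interval containing $1/\kappa$, and $\cN=\cA(I'',J)$. For every normal state, $\norm{(\omega\circ\delta_t-\omega_0)|_\cN}\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The algebras $\delta_t(\cN)$ decrease with $t$. Let $Z$ lie in their intersection. By (i), $Z$ commutes with $W(\rho)\otimes W(\rho')$ whenever $\rho$ vanishes near $1/\kappa$ and, in case (A), $\rho'$ vanishes near $1/\kappa'$. Any test function $\varphi$ can be made constant near a given point by a change that is small in $H^1$. So the neutral densities $\rho=\varphi'$ of this kind are dense in the one-particle space, and their Weyl operators act irreducibly on $\cK_0\otimes\cK_0$.

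Since $Z$ preserves this subspace, it is a scalar there. It also commutes with unitaries that map this subspace onto each of the other charge sectors, so it is a scalar everywhere. If the claim failed, there would be $t_n\to\infty$ and $A_n$ in the unit ball of $\delta_{t_n}(\cN)$ with $|(\omega-\omega_0)(A_n)|$ bounded below. A $\sigma$-weak cluster point of the $A_n$ is a scalar, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:tail}
If $t\ge s\ge0$ and $I'$ is an interval with $\gamma_sI'\subset I$, then
\begin{equation}
\big\lVert S\big(I'\times[V(-t),V(-s)]\big)-1\big\rVert\le C\big(\ee^{-\kappa s}|I'|\big)^\nu .
\end{equation}
In case (A), the same holds with the two coordinates exchanged and $\kappa$ replaced by $\kappa'$.
\end{lemma}

\begin{proof}
By covariance we may take $s=0$. Cut the region into slices with $-j-1\le v\le-j$. The map $\gamma_j$ takes the $j$-th slice to a subrectangle of $I\times[V(-1),0]$ of area at most $C\ee^{-\kappa j}|I'|$. By~\eqref{eq:Lbound}, Lemma~\ref{lem:sew} and unitarity, its S-matrix differs from $1$ by at most $C(\ee^{-\kappa j}|I'|)^\nu$. All factors are unitary, so these errors add.
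\end{proof}

In case (B), the regions $[U(-t),U(-s)]\times J$ and $[U(-t),0]\times J_s$ lie in $x\ge s/2$. Their S-matrices therefore equal $1$ for large $s$.

\subsection{Proof of theorem~\ref{thm:relax} (Relaxation)}

The theorem follows from a lower bound that is common to all states.

\begin{lemma}\label{lem:minor}
There are a constant $b\ge1$ and a normal state $\omega_*$ on $\cM$ with the following property. For every normal state $\omega$ and all sufficiently large $t$, depending on $\omega$, there is a positive functional $\varrho_t$ on $\cM$ with
\begin{equation}\label{eq:minor}
\varrho_t\le b^2\,\omega\circ\alpha_t,\qquad\norm{\varrho_t-\omega_*}\le\tfrac14 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\epsilon=1/72$. The choices in Steps 1 to 3 do not depend on $\omega$ or $t$.

\emph{Step 1: splitting the region.} For $t\ge s'\ge s>0$ put $I'=[U(-s),U_+]$ and
\[
R^{\rm old}=[U(-t),U(-s)]\times[V(-t),0],\quad
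R^{1}=[U(-t),U(-s)]\times J,\quad
R^{2}=I'\times[V(-t),V(-s')].
\]
The rest $R^{\rm new}$ of $R_t$ does not depend on $t$, and has $U\in I'$. By~\eqref{eq:causal},
\[
S(R_t)=S(R^{\rm new})S(R^2)S(R^1)S(R^{\rm old}).
\]
Using Lemma~\ref{lem:tail} and the comment after it, fix first $s$ and then $s'$ so that for all $t\ge s'$,
\begin{equation}\label{eq:step1}
\norm{S(R_t)-S(R^{\rm new})S(R^{\rm old})}\le2\epsilon .
\end{equation}

\emph{Step 2: switching off the interaction in $R^{\rm new}$.} Approximate $S(R^{\rm new})$ to within $\epsilon$ by a grid product. For any vector $\Xi$, unitarity gives
\[
\Big\lVert\Big(\prod_c\ee^{\ii L(c)}-1\Big)\Xi\Big\rVert\le\sum_c\norm{L(c)\Xi}.
\]
Approximate each $L(c)$ in norm by a finite sum of operators $\psi_\pm(h)\otimes\psi_\pm(k)$, and bound the second factors by their norms. We obtain finitely many operators $X_j=\psi_{\pm}(h_j)$, with $h_j$ supported in $I'$, such that for all unit vectors
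\begin{equation}\label{eq:step2}
\norm{(S(R^{\rm new})-1)\Xi}\le2\epsilon+\sum_j\norm{X_j\Xi}.
\end{equation}
Choose real test functions $\varphi$ and $\chi$ with $\varphi(U)=U$ on $I'$, $\chi=1$ on $I$, and $\chi$ supported in $U>U(-s)$. For $\theta\in[0,2\pi]$ put $Y_\theta=Y(\theta\chi)Y(\lambda\varphi)$. By (iii),
\[
Y_\theta^*X_jY_\theta=\psi_\pm\big(h_j\ee^{\pm\ii\theta\chi}\ee^{\pm\ii\lambda U}\big).
\]
Insert this in~\eqref{eq:vacnorm}. The part $p>p_0$ of the integral is at most $Cp_0^{a-1}\norm{h_j}_2^2$. For fixed $p_0$, the remaining part tends to zero as $\lambda\to\infty$ by the Riemann--Lebesgue lemma. This is uniform in $\theta$, because the functions $h_j\ee^{\pm\ii\theta\chi}$ form a compact set in $L^1$. We fix $\lambda$ so that
\begin{equation}\label{eq:step2b}
\sum_j\norm{X_jY_\theta\Omega}\le\epsilon\qquad\text{for all }\theta .
\end{equation}

\emph{Step 3: producing the wave from behind the horizon.} The vectors $Y_\theta\Omega$ depend continuously on $\theta$ and have charge zero. By (iv) and compactness, there is a piecewise constant family $B_\theta\in\cA([U_++1,U_++2])$ with
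\begin{equation}\label{eq:step3}
\norm{(B_\theta-Y_\theta)\Omega}\le\epsilon .
\end{equation}
Let $b=\max(1,\sup_\theta\norm{B_\theta})$. Let $I''$ be a bounded interval containing $I'$, $[U_++1,U_++2]$ and the supports of $\varphi$ and $\chi$, and put $\cN=\cA(I'',J)$.

\emph{Step 4: the estimate.} Represent $\omega\circ\delta_t$ by a unit vector $\Psi$ in $\cK\otimes\cK\otimes\ell^2$. The operators
\[
(B_\theta-Y_\theta)^*(B_\theta-Y_\theta)\qquad\text{and}\qquad Y_\theta^*X_j^*X_jY_\theta
\]
lie in $\cN$ and are uniformly bounded. By Lemma~\ref{lem:fresh}, \eqref{eq:step2b} and~\eqref{eq:step3}, we have for large $t$ and all $\theta$
\begin{equation}\label{eq:step4}
\norm{(B_\theta-Y_\theta)\Psi}\le2\epsilon,\qquad
\sum_j\norm{X_jY_\theta\Psi}\le2\epsilon,\qquad
\norm{(\omega\circ\delta_t-\omega_0)|_\cN}\le\epsilon .
\end{equation}
Define
\[
\varrho_t(A)=\frac1{2\pi}\int_0^{2\pi}\big\langle S(R_t)B_\theta\Psi,\;A\,S(R_t)B_\theta\Psi\big\rangle\dd\theta,\qquad A\in\cM .
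\]
The operator $S(R_t)^*AS(R_t)$ is localised in $U\le U_+$, so by (i) it commutes with $B_\theta$. Together with~\eqref{eq:alpha}, this gives the first claim in~\eqref{eq:minor}.

For the second claim, note that $X_j^*X_j\in\cA(I')$ commutes with $S(R^{\rm old})$. Hence
\[
\norm{X_jS(R^{\rm old})Y_\theta\Psi}=\norm{X_jY_\theta\Psi},
\]
whatever $S(R^{\rm old})$ has done to the ingoing field. Combining~\eqref{eq:step1}, \eqref{eq:step2} and~\eqref{eq:step4}, we get
\[
\norm{S(R_t)B_\theta\Psi-S(R^{\rm old})Y_\theta\Psi}\le8\epsilon .
\]
Replacing the first vector by the second thus changes $\varrho_t$ by at most $8\epsilon(2+8\epsilon)\le17\epsilon$ in norm.

Now $Y(\theta\chi)$ also commutes with $S(R^{\rm old})$, and by (iii) it acts on $\cM$ as the gauge transformation by the angle $\theta$. The average over $\theta$ therefore replaces $A$ by its neutral part $\mathcal E(A)\in\cA(I,J)$. By (i), $\mathcal E(A)$ commutes with $S(R^{\rm old})$, which then cancels. What is left is the expectation of $Y(\lambda\varphi)^*\mathcal E(A)Y(\lambda\varphi)\in\cN$ in the state $\omega\circ\delta_t$. By~\eqref{eq:step4}, it differs by at most $\epsilon\norm A$ from
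\[
\omega_*(A):=\omega_0\big(Y(\lambda\varphi)^*\mathcal E(A)Y(\lambda\varphi)\big).
\]
The total error is $18\epsilon=\frac14$.
\end{proof}

We first show that the initial state is forgotten. Let $\omega$ and $\omega'$ be normal states, with functionals $\varrho_t$ and $\varrho'_t$ as in the lemma. These have mass at least $\frac34$ and differ by at most $\frac12$. Since $\omega\circ\alpha_t-b^{-2}\varrho_t$ is positive, its norm is at most $1-\frac34b^{-2}$, and likewise for $\omega'$. For large $t$, therefore,
\[
\norm{(\omega-\omega')\circ\alpha_t}\le2\big(1-\tfrac34b^{-2}\big)+\tfrac12b^{-2}=2-b^{-2}.
\]
Let $\mu$ be a Hermitian normal functional with $\mu(1)=0$. The norm $\norm{\mu\circ\alpha_t}$ decreases to some limit $d$. The Jordan decomposition writes $\mu\circ\alpha_s$ as $\frac12\norm{\mu\circ\alpha_s}(\omega-\omega')$ with normal states $\omega$ and $\omega'$. Hence $d\le(1-\frac12b^{-2})\norm{\mu\circ\alpha_s}$ for every $s$, and so $d=0$. We have shown that
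\begin{equation}\label{eq:forget}
\norm{(\omega-\omega')\circ\alpha_t}\to0\qquad\text{for all normal states }\omega,\omega' .
\end{equation}

It remains to find an invariant normal state. We use the decomposition of a functional into normal and singular parts~\cite[Ch.~III]{takesaki}. It is linear, preserves positivity, and the norms of the two parts add. Take $\omega=\omega_0$ in Lemma~\ref{lem:minor}, and average $\omega_0\circ\alpha_t$ and $\varrho_t$ over the integers $n<t\le2n$. Let $(\bar\omega,\bar\varrho)$ be a joint weak-$*$ cluster point as $n\to\infty$. Then
\[
\bar\omega\circ\alpha_1=\bar\omega,\qquad0\le\bar\varrho\le b^2\bar\omega,\qquad\norm{\bar\varrho-\omega_*}\le\tfrac14 .
\]
Since $\omega_*$ is normal, $\bar\varrho$ has a non-zero normal part. So the normal part $\bar\omega_{\rm n}$ of $\bar\omega$ is non-zero too.

The functional $\bar\omega_{\rm n}\circ\alpha_1$ is normal and dominated by $\bar\omega$, hence by $\bar\omega_{\rm n}$. It has the same mass as $\bar\omega_{\rm n}$, so the two are equal. Let $\omega_\infty$ be the normalisation of $\bar\omega_{\rm n}$. For each $s$, the state $\omega_\infty\circ\alpha_s$ is also normal and invariant under $\alpha_1$, so it equals $\omega_\infty$ by~\eqref{eq:forget}. Convergence and uniqueness now follow from~\eqref{eq:forget} with $\omega'=\omega_\infty$. \qed

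\subsection{Proof of theorem~\ref{thm:temp} (Hawking temperature)}

Cut $R_t$ along the lines $U=0$ and $V=0$. Cut its part $I\times[V(-t),0]$ further at the endpoints of $I_s$, and its part $[U(-t),0]\times J$ at the endpoints of $J_s$. By~\eqref{eq:causal}, $S(R_t)$ is a product of the S-matrices of these pieces.

By (i), all of them commute with $\cA_s$, except those of $I_s\times[V(-t),0]$ and $[U(-t),0]\times J_s$. By Lemma~\ref{lem:tail}, these two differ from $1$ by at most $C\ee^{-\nu\kappa s}$ and $C\ee^{-\nu\kappa's}$. In case (B), the second equals $1$ for large $s$. Hence for $A\in\cA_s$ and all $t$,
\[
\norm{S(R_t)^*A\,S(R_t)-A}\le C\big(\ee^{-\nu\kappa s}+\ee^{-\nu\kappa's}\big)\norm A,
\]
with the second term omitted in case (B). We apply $\omega_0=\omega_0\circ\delta_t$, use~\eqref{eq:alpha}, and let $t\to\infty$. \qed

\subsection{Proof of theorem~\ref{thm:flux} (Energy flux)}

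We work in the static region with the coordinates $u,v\ge0$. Multiplying $\psi_\pm(U)$ by $(\dd U/\dd u)^{a/2}$, and likewise for $V$, turns the coupling into $G=\frac12P(x)$ with $P=gf^\nu$. The function $P$ and all its derivatives decay exponentially as $|x|\to\infty$.

For $F$ supported in a rectangle $O$, Bogoliubov's formula defines the interacting vertex operator
\begin{equation}
\Lint(F)=\iota_O\Big(-\ii\,S(O)^*\,\partial_\lambda S(O;G+\lambda F)\big|_{\lambda=0}\Big).
\end{equation}
It is linear in $F$, independent of $O$ by~\eqref{eq:causal}, and covariant by~\eqref{eq:cov}. Translations of $u$ alone, or of $v$ alone, are affine in $(U,V)$ and so unitarily implemented. The constant in~\eqref{eq:Lbound} is thus the same for all unit squares. Lemma~\ref{lem:sew} and Cauchy's estimate give
\begin{equation}\label{eq:Lint}
\norm{\Lint(F1_c)}\le C\norm F_{C^2(c)}
\end{equation}
for all rectangles $c$ with sides at most $1$. By stationarity, $\omega_\infty(\Lint(F))=\iint F\,m(x)\dd u\dd v$ for a distribution $m$ whose translates are bounded. In covariant terms, $m=f^{a/2}\omega_\infty(V_\beta+V_{-\beta})$.

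We quote the following facts about the free outgoing field~\cite{segal,bmt}. For a real test function $h(u)$, the smeared stress tensor $T(h)$ is self-adjoint and has $\Omega$ in its domain. It is affiliated with the algebra $\cA$ of any interval containing the support of $h$. If $\tau_s$ is the flow of $h\partial_u$, then
\[
\ee^{\ii sT(h)}\psi_\pm(u)\ee^{-\ii sT(h)}=\tau_s'(u)^{a/2}\psi_\pm(\tau_su).
\]
We normal-order with respect to $u$, so that $\omega_0(T(h))=\frac{\kappa^2}{48\pi}\int h$. Covariant normal ordering adds the same function of $r$ to $T_{uu}$ and $T_{vv}$, and does not affect $\Phi$~\cite{dfu}.

Let $h$ be supported in $(0,u_1)$, and let $O=[0,u_1]\times[0,v]$. The interacting component $T_{uu}$, smeared with $h$ at fixed $v$, is $T(h;v)=S(O)^*T(h)S(O)$. Conjugation with $\ee^{\ii sT(h)}$ maps grid products to grid products. It therefore turns $S(O;G)$ into $S(O;G_s)$, where
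\[
G_s(\tau_su,v)=\tau_s'(u)^{-\nu}G(u,v).
\]
This family is differentiable in norm, so $S(O)$ preserves the domain of $T(h)$. Differentiating at $s=0$ gives
\begin{equation}\label{eq:ward}
T(h;v)=T(h)-\Lint(F_h1_O),\qquad F_h=h\,\partial_uG+\nu h'G .
\end{equation}
This is the integrated conservation law, with the factor $\nu$ found in~\cite{fc}.

By~\eqref{eq:cov}, $\alpha_t$ maps $T(h;v)$ to $T(h(\cdot-t);v+t)$. Apply~\eqref{eq:ward} to the latter, and cut the support of the last term into unit squares. By~\eqref{eq:Lint} and the decay of $P$, this term is bounded uniformly in $t$. The bound tends to zero if the segment is moved towards $x=-\infty$.

Under the assumption on $\omega$, the distributions of $T(h;v)$ in the states $\omega\circ\alpha_t$ thus have bounded second moments. They converge in total variation by Theorem~\ref{thm:relax}, so their means converge. By stationarity, the limit has the form $\int h(u)\,e_{\rm out}(\frac{v-u}2)\dd u$ for a distribution $e_{\rm out}$. Taking $\omega=\omega_0$ shows that $e_{\rm out}(x)\to\kappa^2/(48\pi)$ as $x\to-\infty$. Here and below, limits in $x$ are taken after smearing with a translated test function. In the same way $T_{vv}$ gives a distribution $e_{\rm in}$, which tends to $\kappa'^2/(48\pi)$ as $x\to+\infty$.

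Now integrate~\eqref{eq:ward} against $-k'(v)$, for a test function $k$ supported in $v>0$. This replaces $F_h1_O$ by $F_hk$. The integral may be taken inside $\Lint$, because this is true for each grid and the limit in Lemma~\ref{lem:sew} is uniform. Taking the expectation in $\omega_\infty$, we find
\[
\partial_ve_{\rm out}=-m\,\partial_uG+\nu\,\partial_u(Gm),
\]
and the same equation for $e_{\rm in}$ with $u$ and $v$ exchanged. On functions of $x$ we have $\partial_v=-\partial_u=\frac12\partial_x$. Therefore
\begin{equation}
e_{\rm out}'=e_{\rm in}'=\tfrac12P'm-\tfrac\nu2(Pm)' ,
\end{equation}
and $\Phi=e_{\rm out}-e_{\rm in}$ is constant. Since $Pm$ tends to zero at both ends, integrating the equation for $e_{\rm out}$ gives
\[
\Phi=\frac{\kappa^2-\kappa'^2}{48\pi}+\frac12\int P'(x)\,m(x)\dd x .
\]
This is~\eqref{eq:flux}, because $f^{a/2}\partial_r(gf^\nu)=\nu f'g+fg'$. For $g=\lambda g_0$ with $|\lambda|\le1$, the bound~\eqref{eq:Lint} is uniform in $\lambda$ while $P$ is proportional to $\lambda$. This proves the last claim. \qed

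\end{document}
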